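\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathscr C}
\newcommand{\MM}{\mathcal M}
\newcommand{\sa}{\mathsf a}
\newcommand{\sm}{\mathsf m}
\newcommand{\cc}{\mathrm c}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}

\title[Free field and cover time on percolation clusters]
{Maximum of the free field and cover time\\on planar percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gaussian free field and the simple random walk on the supercritical cluster of bond percolation on $\Z^2$. For every $p\in(1/2,1)$ we prove that the maximum of the field in a box of side $N$ is asymptotic to $\sm(p)\log N$, and that the cover time of the giant cluster on the torus is asymptotic to $\sm(p)^2\log^2N$ times the number of its edges. The constant is an explicit function of the effective conductivity and of a trap exponent, whose existence we establish. For $0.9\le p\le0.99999$ it strictly exceeds the value predicted by homogenization. Hence the limit theorem of Schweiger and Zeitouni, proved for $p$ close to one, does not extend to the whole supercritical phase.
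\end{abstract}

\maketitle

\section{Introduction}

Let $\omega$ be Bernoulli bond percolation on $\Z^2$ with parameter $p\in(1/2,1)$ and law $\PP$. Put $q:=1-p$, let $\CC(x)$ be the open cluster of $x$ and let $\CC_\infty$ be the infinite cluster. We view open edges as unit resistors and write $R(\cdot,\cdot)$ for effective resistance. The \emph{Gaussian free field} on $\CC_\infty$ in the box $V_N:=[-N/2,N/2)^2\cap\Z^2$ is the random function $\phi\colon\CC_\infty\to\R$ that vanishes off $V_N$ and has density proportional to
\begin{equation}
\exp\Bigl\{-\frac12\sum_{\{x,y\}\text{ open}}(\phi_x-\phi_y)^2\Bigr\}.
\end{equation}
We denote its maximum over $\CC_\infty\cap V_N$ by $\MM_N$. For percolation on the torus $(\Z/N\Z)^2$, let $\CC_N$ be the largest cluster and $E_N$ its edge set. The \emph{cover time} $T_N$ is the number of steps that the simple random walk on $\CC_N$ takes to visit every vertex.

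\smallskip
It is helpful to begin with the full lattice, $p=1$. The field then has $N^2$ values, with variances at most $\frac1{2\pi}\log N+O(1)$, so a union bound gives $\MM_N\le(\sqrt{2/\pi}+o(1))\log N$. Bolthausen, Deuschel and Giacomin \cite{BDG} showed that this is sharp, and Bramson, Ding and Zeitouni \cite{BDZ} proved that the centered maximum converges in law. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} proved that $T_N\sim\frac4\pi N^2\log^2N$. Ding, Lee and Peres \cite{DLP}, Ding \cite{Ding} and Zhai \cite{Zhai} later tied the two problems together on general graphs.

For $p<1$ the cluster behaves on large scales as a lattice with the \emph{effective conductivity}
\begin{equation}
\label{def-a}
\sa:=\inf_f\,\E\Bigl[\1_{\{0\in\CC_\infty\}}\sum_{i=1,2}\omega_{0,e_i}\bigl(\delta_{i1}+f\circ\tau_{e_i}-f\bigr)^2\Bigr]\in(0,1].
\end{equation}
Here $\tau_x$ is the shift by $x$ and $f$ runs over local functions. The walk scales to Brownian motion (Berger and Biskup \cite{BB}, Mathieu and Piatnitski \cite{MP}), and the Green function has the logarithmic asymptotics of the homogenized lattice (Dario and Gu \cite{DG}). This suggests that
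\begin{equation}
\label{naive}
\MM_N\sim\sqrt{2/(\pi\sa)}\,\log N.
\end{equation}
Schweiger and Zeitouni \cite{SZ} proved \eqref{naive}, together with convergence in law of the centered maximum, for $p$ sufficiently close to one. They left the rest of the supercritical phase open. For general $p$, Abe \cite{Abe} showed that the largest cluster in a box has resistance diameter of order $\log N$ and cover time of order $N^2\log^2N$. We know of no earlier result that identifies the constant for the maximum away from $p=1$, or the constant for the cover time.

The difficulty comes from \emph{traps}. A box of side $N$ contains dead ends whose resistance is of order $\log N$, and at their tips the variance of the field is too large by a constant factor. Abe used such dead ends to show that percolation changes the order of the cover time in dimensions $d\ge3$. In the plane they compete with the bulk on equal terms.

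So, does \eqref{naive} hold for all $p>1/2$? We show that it does not, and we find the correct constant for every $p$.

\smallskip
Our argument has a parallel in the way in which Biskup and Prescott \cite{BP} proved a quenched CLT in a medium with traps. They split the medium into a regular part and holes of logarithmic size. On the regular part, harmonicity turns estimates that hold on average into estimates that hold at every point. The maximum principle then carries these across the holes. On the diffusive scale the holes leave no trace. In planar resistances, which are themselves logarithmic, the holes survive as an additive term. Our main task is to find the exponential tail of that term.

\section{Main results and outline}

For a finite connected graph $A$, let $R_A$ be the effective resistance in $A$ and let $D(A):=\max_{x,y}R_A(x,y)$. Define the \emph{trap exponent} by
\begin{equation}
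\label{def-kappa}
\kappa:=\liminf_{r\to\infty}\,-\frac1r\log Z(r),\qquad
Z(r):=\PP\bigl(\CC(0)\text{ is finite},\ D(\CC(0))\ge r\bigr).
\end{equation}
Abbreviate $g:=1/(2\pi\sa)$ and define $\sm>0$ by
\begin{equation}
\label{def-m}
\sm^2:=\max_{0\le\xi\le2/\kappa}2(2-\kappa\xi)(g+\xi).
\end{equation}
Explicitly,
\begin{equation}
\label{m-explicit}
\sm=\begin{cases}
\sqrt{\dfrac2{\pi\sa}},&\text{if }\kappa\ge4\pi\sa,\\[3mm]
\sqrt{\dfrac2\kappa}\,\Bigl(1+\dfrac\kappa{4\pi\sa}\Bigr)>\sqrt{\dfrac2{\pi\sa}},\quad&\text{if }\kappa<4\pi\sa.
\end{cases}
\end{equation}

\begin{theorem}
\label{thm-main}
Let $p\in(1/2,1)$. Then the lower limit in \eqref{def-kappa} is a limit and $0<\kappa<\infty$. Moreover:
\begin{enumerate}
\item For $\PP$-a.e.\ $\omega$, we have $\MM_N/\log N\to\sm$ in probability with respect to the field.
\item For any choice of the starting vertex, $T_N/(|E_N|\log^2N)\to\sm^2$ in probability with respect to the joint law of the cluster and the walk.
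\end{enumerate}
\end{theorem}

Both alternatives in \eqref{m-explicit} occur:

\begin{theorem}
\label{thm-phases}
We have $\kappa>4\pi\sa$ for $p$ sufficiently close to one, while $\kappa<4\pi\sa$ whenever $0.9\le p\le0.99999$. In particular, \eqref{naive} fails throughout the latter interval.
\end{theorem}

\begin{remark}
Some restriction on $p$ in \cite{SZ} is thus necessary, and the threshold there cannot be smaller than $0.99999$. We do not determine which alternative holds for $p<0.9$, nor whether the equation $\kappa=4\pi\sa$ has a unique solution.
\end{remark}

The proof of Theorem~\ref{thm-main} has two ingredients. Let $B_n(x)$ be the set of vertices within Euclidean distance $n$ of $x$, and let $B_n:=B_n(0)$. Define the \emph{local resistance} at $x$ by
\begin{equation}
\rho(x):=R\bigl(x,B_h(x)^\cc\bigr),\qquad h:=(\log N)^{6/5}.
\end{equation}
The radius $h$ exceeds the size of all holes in $V_N$, while $\log h=o(\log N)$. The first ingredient says that beyond this radius the cluster acts as the homogenized lattice.

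\begin{proposition}
\label{prop-res}
Let $\epsilon>0$. For $N$ large, with probability at least $1-N^{-5}$, either $\rho(0)=\infty$ or
\begin{equation}
\label{res}
\bigl|R(0,B_L^\cc)-\rho(0)-g\log L\bigr|\le\epsilon\log N,\qquad h\le L\le2N.
\end{equation}
\end{proposition}

Sharper estimates of this kind follow from quantitative homogenization \cite{DG,SZ}. We include a short proof that needs only the sublinearity of the corrector.

The second ingredient is where the novelty lies. It states that the best rate achieved along a subsequence in \eqref{def-kappa} is achieved at all large scales, and by traps that can be attached to the infinite cluster.

\begin{theorem}
\label{thm-traps}
For each $\epsilon>0$ there is $C_\epsilon<\infty$ such that the following holds for all large $s$. There are a lattice rectangle $\Lambda$ with sides at most $C_\epsilon\sqrt s$, a vertex $a\in\Lambda$, and a vertex $b$ on the left side of $\Lambda$, such that
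\begin{equation}
\PP\bigl(s\le R_\Lambda(a,b)<\infty\bigr)\ge\e^{-(\kappa+\epsilon)s}.
\end{equation}
Here $R_\Lambda$ is computed using only the open edges inside $\Lambda$.
\end{theorem}

It follows that about $N^{2-\kappa\xi}$ vertices of $V_N$ have local resistance at least $\xi\log N$. By \eqref{res}, a vertex with local resistance $\xi\log N$ has variance about $(g+\xi)\log N$. The union bound then leads to \eqref{def-m}, and a comparison with the field on the full lattice shows that it is sharp.

Theorem~\ref{thm-traps} does not follow by placing traps end to end. A trap saves closed edges by folding onto itself, so its ends may be buried inside it. The same obstacle is familiar for self-attracting self-avoiding walks \cite{TJOW}; a related subadditivity problem for the chemical distance in $d\ge3$ is treated by Dembin and Nakajima \cite{DN}. A trap may also contain large chambers, which take up a great deal of room. We first remove the chambers and cut the remainder into small beads. We then scatter many copies of the result at random, allow them to overlap, and rewire almost all of the beads into one chain along an Euler circuit.

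\smallskip
Section~\ref{sec-perc} collects percolation estimates and proves Theorem~\ref{thm-phases}. Section~\ref{sec-corr} derives Proposition~\ref{prop-res} from the properties of the corrector. In Section~\ref{sec-max} we prove Theorem~\ref{thm-main} assuming Theorem~\ref{thm-traps}, which is then proved in Section~\ref{sec-traps}. Constants $c$ and $C$ depend only on $p$.

\section{Percolation estimates}
\label{sec-perc}

Call a dual edge \emph{dual-open} if it crosses a closed edge. For a set $V$ of dual vertices, let $\|V\|$ be the number of edges in the union of the dual clusters that meet $V$. The dual model is subcritical, so its cluster size has an exponential tail \cite[Theorems~6.75 and~11.11]{Grimmett}. Hence there is $\beta=\beta(p)>0$ with $\E\,\e^{\beta\|\{v\}\|}\le\e$. Counting lattice animals shows that we may take $\beta(p)\to\infty$ as $p\uparrow1$. If we explore the clusters of $V$ one at a time, each new cluster is dominated by an unconditioned one. Thus
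\begin{equation}
\label{dual}
\E\,\e^{\beta\|V\|}\le\e^{|V|}.
\end{equation}
Since a finite cluster is surrounded by a dual-open circuit, we also get
\begin{equation}
\label{diam}
\PP\bigl(\CC(0)\text{ is finite},\ \CC(0)\not\subset[-n,n]^2\bigr)\le Cn\e^{-\beta n},\qquad n\ge1.
\end{equation}

We will use two more standard facts. First, for a rectangle with sides $n\le n'$,
\begin{equation}
\label{cross}
\PP(\text{there are }cn\text{ edge-disjoint open crossings the long way})\ge1-Cn'\e^{-cn}.
\end{equation}
This follows from exponential decay in the dual, Menger's theorem and \cite[Theorem~2.45]{Grimmett}; cf.\ \cite[Lemma~11.22]{Grimmett}. Second, let $\mathscr F$ be a family of edge sets of size at most $k$. Suppose that every configuration in an event $\mathcal A$ can be moved into the event $\mathcal A'$ by closing the edges of some $F\in\mathscr F$. Then
\begin{equation}
\label{modify}
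\PP(\mathcal A)\le\sum_{F\in\mathscr F}\PP(\mathcal A'\mid F\text{ is closed})\le|\mathscr F|\,q^{-k}\,\PP(\mathcal A').
\end{equation}

The next lemma is deterministic. Its first part is a planar form of an argument of Antal and Pisztora \cite{AP}.

\begin{lemma}
\label{lemma-geom}
Let $A$ be a finite cluster.
\begin{enumerate}
\item Let $\pi$ be a lattice path between $x,y\in A$, and let $V$ contain an endpoint of the dual of each edge of $\pi$. Then the graph distance in $A$ from $x$ to $y$ is at most $|\pi|+8\|V\|$.
\item Let $F$ be a set of edges of $A$. There is a set $V$ of at most $3|F|+1$ dual vertices adjacent to $A$ such that the components $H$ of $A\setminus F$ obey $\sum_H\sqrt{|H|}\le2|F|+2\|V\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider a stretch of $\pi$ between consecutive visits to $A$ that is not an edge of $A$. It starts with a closed edge and runs inside one face of the plane graph $A$. The boundary of this face is connected. The unit squares lining that boundary belong to a single dual cluster, namely the one crossing the closed edge. A dual cluster with $k\ge1$ edges has at most $2k$ squares, and so it borders at most $8k$ edges. These face boundaries, together with the edges of $\pi$ that lie in $A$, connect $x$ to $y$.

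(2) Each $H$ is surrounded by a dual circuit of length at least $\sqrt{|H|}$ that crosses only edges with exactly one endpoint in $H$. Such edges are closed or belong to $F$, and each is crossed by at most two of the circuits. There are at most $|F|+1$ circuits. Deleting the duals of $F$ from them leaves at most $3|F|+1$ connected dual-open sets, and we pick one vertex in each.
\end{proof}

\begin{lemma}
\label{lemma-kappa}
We have $0<\kappa\le\log\frac1{pq}$, and $\kappa\to\infty$ as $p\uparrow1$.
\end{lemma}

\begin{proof}
A given Hamiltonian path of an $n\times n$ square is a cluster with probability $p^{n^2-1}q^{(n+1)^2}$, and its resistance is $n^2-1$. This gives the upper bound.

For the lower bound put $\delta:=\min\{1/8,\beta/128\}$. Resistance is at most graph distance. Apply \eqref{diam} with $n=\delta r$. For each pair of points in $[-\delta r,\delta r]^2$, apply Lemma~\ref{lemma-geom}(1) and \eqref{dual} to a fixed shortest lattice path. This yields
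\[
Z(r)\le Cr\e^{-\beta\delta r}+Cr^4\e^{4\delta r-\beta r/16},
\]
whence $\kappa\ge\beta\min\{\delta,1/32\}$.
\end{proof}

\begin{lemma}
\label{lemma-good}
There are $C_0,C_1<\infty$ such that, with $\Lambda_r:=[-C_0r,C_0r]^2$ and $r$ large, the following event $\mathcal G_r$ has probability at least $1-\e^{-(\kappa+1)r}$:
\begin{enumerate}
\item $\CC(0)$ is infinite or is contained in $\Lambda_r$.
\item Every cluster $A\subset\Lambda_r$ has graph diameter at most $C_1r-1$.
\item For every cluster $A\subset\Lambda_r$ and every set $F$ of its edges, the components $H$ of $A\setminus F$ obey $\sum_H\sqrt{|H|}\le C_1(r+|F|\log r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_0$ using \eqref{diam}. Part (2) follows, for $C_1$ large, from Lemma~\ref{lemma-geom}(1), \eqref{dual} and a union bound over pairs of points. By \eqref{dual}, the probability that some set $V$ of dual vertices adjacent to $\Lambda_r$ has $\|V\|>C'(r+|V|\log r)$ is at most
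\[
\sum_{j\ge1}(Cr^2)^j\,\e^{-\beta C'(r+j\log r)}.
\]
This is less than $\e^{-(\kappa+2)r}$ for $C'$ large. Now (3) follows from Lemma~\ref{lemma-geom}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-phases}]
The first claim follows from Lemma~\ref{lemma-kappa} and $\sa\le1$. For the second we bound $\sa$ from below.

For a dual vertex $v$, let $v_2+w(v)$ be the average of the second coordinate over the dual cluster of $v$. The increments of this function across primal edges define a stationary, divergence-free flow $\theta$ with mean $e_1$ that vanishes on closed edges. On each finite cluster $\theta$ is a circulation, so by mass transport its restriction to $\CC_\infty$ still has mean $e_1$. Pairing this restriction with the vector field in \eqref{def-a} and using Cauchy--Schwarz, we get
\[
\frac1\sa\le\E|\theta|^2=1+\E|\nabla w|^2\le1+8\,\E w^2.
\]
Let $\CC^*$ be the dual cluster of a fixed $v$, and assume $q<1/3$. By mass transport, symmetry and counting self-avoiding paths,
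\[
\E w^2=\E\Bigl[\frac1{2|\CC^*|}\sum_{y\in\CC^*}(y_2-v_2)^2\Bigr]
\le\frac18\sum_y|y-v|^2\,\PP(y\in\CC^*)\le\frac12\sum_{n\ge1}n^23^{n-1}q^n.
\]
Therefore
\begin{equation}
\frac1\sa\le1+\frac{4q(1+3q)}{(1-3q)^3}.
\end{equation}
For $10^{-2}\le q\le10^{-1}$ this gives $4\pi\sa>4.9$, while $\kappa<4.7$ by Lemma~\ref{lemma-kappa}. For $10^{-5}\le q\le10^{-2}$ it gives $4\pi\sa>12$, while $\kappa<11.6$.
\end{proof}

\section{Corrector and resistance}
\label{sec-corr}

We recall the harmonic coordinate $\varphi(x)=x+\chi(x)$ on $\CC_\infty$; see \cite{BB} and \cite[Theorems~2.4 and~4.1]{BP}. It is harmonic for the simple random walk on $\CC_\infty$, its increments are stationary and square integrable, and the corrector $\chi$ is sublinear at every point:
\begin{equation}
\label{sublinear}
\max_{x\in\CC_\infty\cap B_n}|\chi(x)|=o(n),\qquad\text{a.s.}
\end{equation}
Put $J(x,y):=\varphi(y)-\varphi(x)$ on the open edges of $\CC_\infty$, and $J:=0$ on all other edges. The corrector is defined by the orthogonal projection that solves \eqref{def-a}. Together with the lattice symmetries, this gives
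\begin{equation}
\label{moments}
\E J(0,e_i)=\sa e_i\quad\text{and}\quad\sum_{i=1,2}\E\bigl[J(0,e_i)\otimes J(0,e_i)\bigr]=\sa\,\mathrm{Id}.
\end{equation}

\begin{lemma}
\label{lemma-annulus}
For each $\lambda>1$ we have $R(B_n,B_{\lambda n}^\cc)\to g\log\lambda$ in probability as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $f$ be smooth, equal to one near $\{|x|\le1\}$ and equal to zero near $\{|x|\ge\lambda\}$. By \eqref{sublinear}, the function $f(\varphi(x)/n)$ on $\CC_\infty$ equals one in $B_n$ and zero off $B_{\lambda n}$ once $n$ is large. By \eqref{diam}, no finite cluster crosses the annulus, so we may extend it by constants to the finite clusters. Its increment along an open edge $(x,y)$ is $n^{-1}(\nabla f(x/n)+o(1))\cdot J(x,y)$, uniformly in the edge. By the Spatial Ergodic Theorem and \eqref{moments}, its Dirichlet energy tends to $\sa\int|\nabla f|^2$. The infimum of this over $f$ is $2\pi\sa/\log\lambda$, which gives the lower bound on the resistance.

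For the upper bound we construct a flow. Since $J$ is divergence-free, there is an $\R^2$-valued function $\Psi$ on the dual lattice whose value to the left of each directed edge $e$ exceeds its value to the right by $J(e)/\sa$. Normalize it to vanish at a dual vertex next to the origin. We claim that, in probability,
\begin{equation}
\label{conjugate}
\max_{|v|\le2\lambda n}\bigl|\Psi(v)-(v_2,-v_1)\bigr|=o(n).
\end{equation}
The argument is the planar one of \cite{BB}. Fix $\delta>0$ and cover the ball by a finite grid of dual lines with spacing $\lfloor\delta n\rfloor$. The bound holds on this grid, by stationarity, \eqref{moments} and the Ergodic Theorem applied to each line. Next, each coordinate of $\Psi$ obeys the maximum principle. Indeed, along the boundary of a finite component of one of its superlevel or sublevel sets, the corresponding coordinate of $\varphi$ would increase strictly around a cycle. So the error inside the grid squares is $O(\delta n)+o(n)$, and \eqref{conjugate} follows.

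On the edges meeting the annulus, let $2\pi\theta(e)$ be the principal value of the increment of $\arg\Psi$ across $e$. Then $\theta$ vanishes on closed edges. By \eqref{conjugate}, with high probability it is divergence-free in the annulus and has unit flux out of $B_n$. As above, its energy tends to
\[
\frac1{4\pi^2\sa}\int_{1<|x|<\lambda}\frac{\mathrm dx}{|x|^2}=g\log\lambda.
\]
Thomson's principle completes the proof.
\end{proof}

By a \emph{voltage} we mean the potential $u$, on a cluster, of the unit current from a vertex $x$ to a set of sinks on which $u=0$. We use the following standard facts (see \cite[Chapters~2 and~3]{LP}), in which $0\le s<t\le u(x)$.
\begin{itemize}
\item[(V1)] The increments of $u$ along open edges are at most one.
\item[(V2)] The truncation $\bar u:=(u\vee s)\wedge t$ has energy $\sum(\nabla\bar u)^2\le\sum\nabla\bar u\,\nabla u=t-s$. Hence the resistance between $\{u\ge t\}$ and $\{u\le s\}$ is at least $t-s$.
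\item[(V3)] The set $\{u\ge t\}$ is connected and contains $x$. Every component of $\{u\le s\}$ contains a sink.
\item[(V4)] If $t-s\ge1$ and $\nabla\bar u\ne0$ on at most $\nu$ edges, then some level in $(s,t)$ that is not a value of $u$ is crossed by at most $\sqrt{\nu/(t-s)}$ open edges.
\end{itemize}
Here (V3) is the maximum principle. For (V4), the number of crossing edges integrates over $(s,t)$ to $\sum|\nabla\bar u|$, which is at most $\sqrt{\nu(t-s)}$ by (V2).

Call $(z,n)$ \emph{regular} if $B_{2n}(z)\setminus B_n(z)$ contains $cn$ open circuits around $z$, with no edge on more than two of them. By \eqref{cross}, applied to four rectangles, this fails with probability at most $C\e^{-cn}$ when $c$ is small.

\begin{lemma}
\label{lemma-osc}
Let $(z,n)$ be regular and let $u$ be a voltage. If each of $\{u\le s\}$ and $\{u\ge t\}$ contains an open path from $B_n(z)$ to $B_{2n}(z)^\cc$, then $t-s\le C$.
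\end{lemma}

\begin{proof}
This is Lebesgue's classical oscillation argument. Assume $s<t$. Every circuit meets both paths, so $\bar u$ varies by $t-s$ along it. Summing over the circuits and using Cauchy--Schwarz and (V2), we get $cn(t-s)\le Cn\sqrt{t-s}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-res}]
Fix $\lambda\ge8$ and $\eta>0$. Put $n_j:=\lambda^jh/2$ and, for those $j\ge0$ with $n_j\le2N$,
\[
R_j^+:=R\bigl(B_{n_j},B_{2n_{j+1}}^\cc\bigr),\qquad R_j^-:=R\bigl(B_{2n_j},B_{n_{j+1}}^\cc\bigr).
\]
Since $h\gg\log N$, the following hold outside an event whose probability decays faster than any power of $N$:
\begin{itemize}
\item $\rho(0)<\infty$ implies $0\in\CC_\infty$, by \eqref{diam};
\item all pairs $(0,n_j)$ are regular;
\item $R_j^\pm\le C\lambda$, by sending equal flows along the disjoint crossings in \eqref{cross}.
\end{itemize}

Call $j$ \emph{atypical} if $R_j^+$ or $R_j^-$ differs from $g\log\lambda$ by more than $g+1$. By Lemma~\ref{lemma-annulus}, this has probability at most some $\delta_N\to0$, uniformly in $j$. There are at most $\log N$ indices, and those of equal parity involve disjoint sets of edges. So the probability that more than $\eta\log N$ of them are atypical is at most $2^{\log N}\delta_N^{(\eta\log N)/2}$. This also decays faster than any power of $N$.

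Suppose that none of these exceptional events occurs and that $\rho(0)<\infty$. The series law gives
\begin{equation}
\label{series}
R(0,B_L^\cc)\ge\rho(0)+\sum_{j\ge1\colon n_{j+1}\le L}R_j^-.
\end{equation}
For the converse, let $u$ be the voltage on $\CC_\infty$ from $0$ to $B_L^\cc$, and let $U(n)$ be its maximum outside $B_n$. By (V2), $u(0)\le\rho(0)+U(h)$. Let $2n_j\le L$, and let $s$ be the minimum of $u$ on $\CC_\infty\cap B_{n_j}$. By (V3) and Lemma~\ref{lemma-osc}, $U(2n_j)\le s+C$. By regularity, no other cluster crosses the $j$-th annulus, so (V2) gives $s\le U(2n_{j+1})+R_j^+$. Summing over $j$ and using that $U(n)=0$ for $n\ge L$, we get
\begin{equation}
\label{converse}
R(0,B_L^\cc)\le\rho(0)+\sum_{j\ge0\colon2n_j\le L}(R_j^++C).
\end{equation}
The sums in \eqref{series} and \eqref{converse} differ from $g\log L$ by at most $(C/\log\lambda+C\lambda\eta+o(1))\log N$. It remains to take $\lambda$ large and then $\eta$ small.
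\end{proof}

For $L\le N/4$, the bound \eqref{res} involves only edges that meet $B_{N/4}$, so it holds on the torus as well. There we need one further estimate.

\begin{lemma}
\label{lemma-torus}
On the torus, with probability tending to one, $\CC_N=\{x\colon\rho(x)<\infty\}$ and
\[
R(x,y)\le R\bigl(x,B_{N/5}(x)^\cc\bigr)+R\bigl(y,B_{N/5}(y)^\cc\bigr)+C,\qquad x,y\in\CC_N.
\]
\end{lemma}

\begin{proof}
By \eqref{cross}, with high probability every rectangle with sides $\lfloor h/10\rfloor$ and $3\lfloor h/10\rfloor$ is crossed the long way. These crossings all lie in one cluster. That cluster meets every ball of radius $h$ and contains every $x$ with $\rho(x)<\infty$. This proves the first claim.

Put $L:=N/20$ and $n:=L/10$. We may assume that $(z,n)$ is regular for all $z$. Let $u$ be the voltage from $x$ to $y$. If $z$ is farther than $2n$ from both $x$ and $y$, then by (V3) and Lemma~\ref{lemma-osc} the oscillation of $u$ on $\CC_N\cap B_n(z)$ is at most $C$. Let $W$ be the complement of $B_L(x)\cup B_L(y)$. Any two points of $W$ are joined by a bounded number of such balls, with consecutive centers at most $n$ apart. So the minimum $s$ and the maximum $t$ of $u$ on $\CC_N\cap W$ obey $t-s\le C$.

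If the set $\{u>t\}$ is nonempty, then it is connected, contains $x$ and avoids $W$. It therefore lies in $B_{4L}(x)$, and (V2) gives $u(x)-t\le R(x,B_{4L}(x)^\cc)$. The same argument bounds $s-u(y)$.
\end{proof}

\section{Maximum and cover time}
\label{sec-max}

In this section we take Theorem~\ref{thm-traps} for granted. Our first step is to identify the tail of the local resistance.

\begin{lemma}
\label{lemma-tail}
The lower limit in \eqref{def-kappa} is a limit and, for each $\xi>0$,
\[
\PP\bigl(\xi\log N\le\rho(0)<\infty\bigr)=N^{-\kappa\xi+o(1)}.
\]
\end{lemma}

\begin{proof}
Take the rectangle $\Lambda$ from Theorem~\ref{thm-traps}, shifted so that $a=0$. Closing all edges that leave $\Lambda$ costs a factor $\e^{-O(\sqrt s)}$. Hence $Z(s)\ge\e^{-(\kappa+2\epsilon)s}$ for all large $s$, and so the limit exists.

Now let $s:=\xi\log N$, so that $\Lambda$ lies well inside $B_h$. Close all edges leaving $\Lambda$ except one at $b$. Open that edge and the lattice circuit immediately surrounding $\Lambda$. This again costs $\e^{-O(\sqrt s)}$. Independently, the circuit is joined to infinity by edges outside it with probability at least $\PP(0\in\CC_\infty)$. When all this happens, $s\le\rho(0)<\infty$. This proves the lower bound.

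For the upper bound, suppose that $s\le\rho(0)<\infty$, and let $u$ be the voltage from $0$ to $B_h^\cc$. By (V4) with $\nu=Ch^2$, some level $t\in(0,(\log N)^{4/5})$ is crossed by at most $C(\log N)^{4/5}$ open edges. After we close them, the cluster of the origin is the finite set $\{u>t\}$. By (V1) it contains a vertex with $u\le t+1$. By (V2) its resistance diameter is thus at least
\[
\frac{(u(0)-t-1)^2}{u(0)-t}\ge s-(\log N)^{4/5}-2.
\]
There are only $N^{o(1)}$ choices for the set of edges that we closed, so \eqref{modify} and \eqref{def-kappa} give the claim.
\end{proof}

We will use the Sudakov--Fernique inequality: if $X$ and $Y$ are centered Gaussian vectors with $E(X_i-X_j)^2\le E(Y_i-Y_j)^2$ for all $i,j$, then $E\max X\le E\max Y$.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The claims about $\kappa$ are contained in Lemmas~\ref{lemma-kappa} and~\ref{lemma-tail}. We treat two fields at once: the field $\phi$ in $V_N$, and the free field on $\CC_N$ pinned at the starting point of the walk, which we also call $\phi$. In both cases $E(\phi_x-\phi_y)^2$ is the resistance between $x$ and $y$, with $V_N^\cc$ wired in the first case. We claim that
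\begin{equation}
\label{mean}
\frac{E\max\phi}{\log N}\longrightarrow\sm
\end{equation}
in $\PP$-probability. For the box, each exceptional event below has probability at most a negative power of $N$. By a union bound, we may assume that \eqref{res} holds around every vertex with finite $\rho$. By \eqref{diam} and Lemma~\ref{lemma-torus}, we may assume that these are exactly the vertices carrying the field.

\smallskip\noindent
\emph{Upper bound.} Put $\sigma_x^2:=\rho(x)+(g+2\epsilon)\log N$. In the box, $E\phi_x^2\le R(x,B_{2N}(x)^\cc)\le\sigma_x^2$. On the torus, Lemma~\ref{lemma-torus} gives $R(x,y)\le\sigma_x^2+\sigma_y^2$, so Sudakov--Fernique lets us replace $\phi$ by independent variables with variances $\sigma_x^2$.

Let $j_0$ be the least integer with $\kappa j_0\epsilon>2$. By Lemma~\ref{lemma-tail} and Markov's inequality, we may assume that no vertex has $j_0\epsilon\log N\le\rho<\infty$. We may likewise assume that, for $0\le j<j_0$, at most $N^{2-\kappa j\epsilon+\epsilon}$ vertices have $j\epsilon\le\rho/\log N<(j+1)\epsilon$. The Gaussian tail bound, summed over these classes, gives
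\[
\frac{E\max\phi}{\log N}\le\max_{0\le j<j_0}\sqrt{2(2-\kappa j\epsilon+\epsilon)(g+j\epsilon+3\epsilon)}+o(1).
\]
The maximum on the right tends to $\sm$ as $\epsilon\downarrow0$. Note also that all variances and resistances are $O(\log N)$.

\smallskip\noindent
\emph{Lower bound.} Fix $\xi\in(0,2/\kappa)$, $\alpha\in(\kappa\xi/2,1)$ and $\epsilon<g\alpha/2$. Let $n:=\lfloor N^{1-\alpha}/100\rfloor$. For $i\in\{1,\dots,n\}^2$, consider the square of side $N^\alpha$ centered at $3N^\alpha i$. It contains $N^{2\alpha-o(1)}$ vertices whose local resistances are independent. Since $2\alpha>\kappa\xi$, Lemma~\ref{lemma-tail} lets us assume that each of these squares contains a vertex $x_i$ with $\xi\log N\le\rho(x_i)<\infty$.

For $i\ne j$ we have $|x_i-x_j|\ge N^\alpha|i-j|$. Short all vertices outside the balls of radius $|x_i-x_j|/3$ around the two points. Then \eqref{res} gives
\begin{equation}
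\label{increments}
E(\phi_{x_i}-\phi_{x_j})^2\ge2(\xi+g\alpha-\epsilon)\log N+2g\log|i-j|-C.
\end{equation}
Let $\psi$ be the free field of the full lattice on $\{1,\dots,n\}^2$, with zero boundary condition. In our normalization,
\[
E(\psi_i-\psi_j)^2\le\frac1\pi\log|i-j|+C\quad\text{and}\quad E\max\psi=\bigl(\sqrt{2/\pi}+o(1)\bigr)\log n.
\]
The first bound is the resistance in $\Z^2$, and the second is the theorem of \cite{BDG} combined with Gaussian concentration. Put $\mu^2:=2\pi(g+\xi-2\epsilon)/(1-\alpha)$. For $N$ large, the right side of \eqref{increments} exceeds $\mu^2(\frac1\pi\log|i-j|+C)$. Indeed, both are affine in $\log|i-j|\in[0,(1-\alpha)\log N]$, and the inequality holds at both endpoints. By Sudakov--Fernique,
\[
E\max\phi\ge\mu\,E\max\psi=\Bigl(2\sqrt{(1-\alpha)(g+\xi-2\epsilon)}+o(1)\Bigr)\log N.
\]
Letting $\epsilon\downarrow0$ and $\alpha\downarrow\kappa\xi/2$, and then optimizing over $\xi$, proves \eqref{mean}.

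\smallskip\noindent
\emph{Part (1).} By Borel--Cantelli, \eqref{mean} and the bound $O(\log N)$ on the variances hold a.s.\ along powers of two. The variances and $E\MM_N$ are nondecreasing in $N$, by the Markov property of the field and Jensen's inequality. So both statements hold along all $N$. Gaussian concentration then gives $\operatorname{Var}(\MM_N)=O(\log N)$, and (1) follows.

\smallskip\noindent
\emph{Part (2).} We use the main theorem of Zhai \cite{Zhai}. Consider a finite connected graph with edge set $E$, resistance diameter $D$ and cover time $T$. Let $M$ be the expected maximum of its free field pinned at the starting vertex. Then, with universal constants,
\[
P\Bigl(\bigl|T-|E|M^2\bigr|\ge|E|\bigl(\sqrt{tD}\,M+tD\bigr)\Bigr)\le C\e^{-ct},\qquad t\ge C.
\]
For $\CC_N$ we have $D=O(\log N)$ and $M=(\sm+o(1))\log N$ with high probability. Taking $t:=\sqrt{\log N}$ gives (2).
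\end{proof}

\section{Traps in series}
\label{sec-traps}

It remains to prove Theorem~\ref{thm-traps}. We first take a near-optimal trap apart, and then assemble many copies of its parts.

Partition $\Z^2$ by a square grid into \emph{cells} of $\ell\times\ell$ vertices. A vertex is \emph{peripheral} if it has a neighbor in another cell. A \emph{bead} is a cluster of the configuration restricted to one cell.

The following notions are deterministic. A \emph{link} is a directed edge between two different cells. A \emph{strand} is a nonempty finite sequence of links, each starting in the cell where its predecessor ends. Its \emph{end cells} are the cell where the first link starts and the cell where the last link ends. Two consecutive links of a strand form a \emph{passage} through a cell; its entrance is the head of the first link and its exit is the tail of the second. A \emph{blueprint} is a finite family of strands in which no edge occurs twice.

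\begin{proposition}
\label{prop-blueprint}
For every $\epsilon\in(0,1/8)$ there are $r\ge1$, an integer $\ell\ge\epsilon^{-2}$, and a blueprint with at most $Cr\ell^{-10}$ strands and at most $4r\ell^{-1/2}$ links, such that the following hold with probability at least $\e^{-(\kappa+C\epsilon)r}$:
\begin{enumerate}
\item The entrance and exit of each passage lie in one bead, and different passages use different beads.
\item These beads contain at most $4r\ell^{-1/2}$ peripheral vertices in total.
\item Their resistances from entrance to exit add up to at least $(1-\epsilon)r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\epsilon$ and let $r\to\infty$ along a sequence on which $Z(r)=\e^{-(\kappa+o(1))r}$. Put $K:=\lceil\log^6r\rceil$ and recall the event $\mathcal G_r$ of Lemma~\ref{lemma-good}.

\smallskip\noindent
\emph{Step 1: Reduction to a chain.} Suppose that $\mathcal G_r$ occurs and that $A:=\CC(0)$ is finite with $D(A)\ge r$. This event has probability $\e^{-(\kappa+o(1))r}$. Let $u$ be the voltage between two vertices that realize $D(A)$.

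For $1\le j\le\lfloor r/K\rfloor$, let $\nu_j$ be the number of vertices with $(j-1)K\le u\le jK$. By (V1), at most $4\nu_j$ open edges cross some level inside this band. So (V4) provides a level $t_j\in((j-1)K,jK)$ that is crossed by at most $2\sqrt{\nu_j/K}$ edges. Let $F$ be the set of edges of $A$ that cross one of the levels $t_j$. Let $S:=\sum_H\sqrt{|H|}$, with the sum over the components of $A\setminus F$.

The levels divide $A$ into layers, each of which is a union of such components. The $j$-th band lies in the two layers adjacent to $t_j$. Hence $\sum_j\sqrt{\nu_j}\le2S$, and so $|F|\le4S/\sqrt K$. Combining this with Lemma~\ref{lemma-good}(3) gives
\[
S\le C_1r+\frac{4C_1\log r}{\sqrt K}\,S.
\]
For $r$ large we conclude that $S\le2C_1r$ and $|F|\le Cr/\log^3r$.

Choose distinct components $H_1,\dots,H_k$ such that $H_1$ contains the sink, $H_k$ contains the source, and consecutive ones are joined by an edge of $F$. Close all of $F$ except one joining edge for each consecutive pair. The $H_i$ now form a cluster in which they are arranged in series; we call them \emph{pieces}.

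Let $x_i$ and $y_i$ be the vertices where this chain enters and leaves $H_i$, with $x_1$ the sink and $y_k$ the source. Put $R_i:=R_{H_i}(x_i,y_i)$. Let $\Delta_i$ be the increment of $u\wedge r$ from $x_i$ to $y_i$, and let $\mathcal E_i$ be its energy in $H_i$. Then $\Delta_i\le2K$ and $\Delta_i^2\le R_i\mathcal E_i$, so that $2\Delta_i-\mathcal E_i\le R_i\wedge4K$. By (V1) and (V2), $\sum\Delta_i\ge r-k$ and $\sum\mathcal E_i\le r$. Altogether,
\begin{equation}
\label{chain}
k\le\frac{Cr}{\log^3r},\qquad\sum_i\sqrt{|H_i|}\le2C_1r,\qquad\sum_i(R_i\wedge4K)\ge r-2k.
\end{equation}

Let $\mathcal A_1$ be the event that some cluster in $\Lambda_r$ is a chain of pieces obeying \eqref{chain}. We have closed $O(r/\log^3r)$ edges out of $O(r^2)$, so \eqref{modify} gives $\PP(\mathcal A_1)\ge\e^{-(\kappa+o(1))r}$. By Lemma~\ref{lemma-good}, the same bound holds for $\mathcal A_1\cap\mathcal G_r$.

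\smallskip\noindent
\emph{Step 2: Removal of the chambers.} On $\mathcal A_1\cap\mathcal G_r$, a shortest open path $\gamma$ from $x_1$ to $y_k$ has at most $C_1r$ vertices. It crosses each $H_i$ in a single subpath $\gamma_i$. Put $\ell_j:=K^{40^j}$ for $0\le j\le\lceil C_1/\epsilon\rceil$. For $\ell$ among these numbers, call a piece
\[
\text{\emph{small} if }|H_i|\le\ell^{1/2},\qquad\text{\emph{medium} if }\ell^{1/2}<|H_i|\le\ell^{20},\qquad\text{\emph{large} otherwise.}
\]
The medium ranges of different $\ell_j$ are disjoint. We may thus choose $\ell$ so that the paths $\gamma_i$ in the medium pieces have at most $\epsilon r$ vertices in total. By \eqref{chain}, there are at most $2C_1r\ell^{-10}$ large pieces. Note that $\ell$ is bounded by a power of $\log r$.

Replace each medium piece by the bare path $\gamma_i$, by closing all edges that meet $\gamma_i$ and are not on $\gamma$. This does not decrease $R_i$. Discard each large piece by closing the edges that join it to its neighbors in the chain. What remains is a family of at most $Cr\ell^{-10}$ clusters in $\Lambda_r$. Their total volume is at most $k\ell^{1/2}+\epsilon r\le r\ell^{1/2}$. By \eqref{chain} and $K\le\ell$, their resistance diameters add up to at least
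\[
r-2k-8C_1Kr\ell^{-10}\ge(1-\epsilon/2)r.
\]

Let $\mathcal A_2$ be the event that, for some $\ell$ among the $\ell_j$, there is a family of clusters in $\Lambda_r$ with these three bounds. Apart from at most $k$ joining edges, all the edges we have closed meet a union of at most $k$ paths with at most $\epsilon r$ vertices. There are at most $r^{Ck}\e^{C\epsilon r}$ such sets of edges, each of size at most $4\epsilon r+k$. So \eqref{modify} gives $\PP(\mathcal A_2)\ge\e^{-(\kappa+C\epsilon+o(1))r}$.

\smallskip\noindent
\emph{Step 3: Cutting into beads.} Suppose that $\mathcal A_2$ occurs. By averaging over the $\ell^2$ translates of the grid, we find one for which the clusters contain at most $4r\ell^{-1/2}$ peripheral vertices. In each cluster take two vertices that realize its resistance diameter. Join them by a sequence of distinct beads, with consecutive beads connected by an open link. These links, if there are any, form a strand. Each link starts in a different bead, so the total number of links is at most $4r\ell^{-1/2}$.

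By Rayleigh monotonicity, the resistance diameter of the cluster is at most the sum of the resistances of these beads and links. The first and last beads contribute at most $\ell^2$ each. The remaining beads, which are those of the passages, thus have total resistance at least
\[
(1-\epsilon/2)r-4r\ell^{-1/2}-Cr\ell^{-8}\ge(1-\epsilon)r.
\]
So (1--3) hold for some value of $\ell$, some translate of the grid and some blueprint in $\Lambda_r$. The blueprint has $O(r/\log^3r)$ links, and hence there are only $\e^{o(r)}$ possible choices. For one of them, (1--3) hold with probability at least $\e^{-o(r)}\PP(\mathcal A_2)$. Taking $r$ large completes the proof.
\end{proof}

The rewiring rests on a version of Fleischner's splitting lemma \cite{Fleischner}. Call a pairing of $\{1,\dots,2k\}$ \emph{shallow} if this set splits into intervals such that, in each interval, the first element is paired with the last and the others are paired consecutively. To \emph{split} a vertex of a multigraph along a pairing of its edges is to replace it by one vertex of degree two for each pair.

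\begin{lemma}
\label{lemma-split}
Let $G$ be a finite connected multigraph without loops in which all degrees are even. Let $v$ be a vertex whose edges are numbered $1,\dots,2k$. Then $v$ can be split along a shallow pairing so that the graph stays connected.
\end{lemma}

\begin{proof}
Suppose $k\ge2$. An Euler circuit decomposes into $k$ excursions from $v$. The excursion that uses edge $2$ cannot use both edge $1$ and edge $3$. Pair edge $2$ with one of these that it does not use, and move this pair to a new vertex. This merges two excursions into one, so the graph stays connected. Repeat with the first three remaining edges until only two are left, and pair those. At every stage the first remaining edge either waits or is paired with the next remaining one. The resulting pairing is therefore shallow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-traps}]
Fix a small $\epsilon$ and take $r$, $\ell$ and the blueprint from Proposition~\ref{prop-blueprint}. These now stay fixed, while the number $M$ of copies will be large. We index the cells by $\Z^2$. The links of the blueprint touch at most $8r\ell^{-1/2}\le r$ cells, which we say it \emph{uses}.

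\smallskip\noindent
\emph{Step 1: Scattering the copies.} Let $n:=\lceil(Mr\ell^3)^{1/2}\rceil$. Translate $M$ copies of the blueprint by independent uniform elements of $\{1,\dots,n\}^2$, measured in cells. Call a pair (copy, cell) a \emph{collision} if the cell is used by this copy and by some other copy. The expected number of collisions is at most $(Mr)^2/n^2\le Mr\ell^{-3}$. Fix translations for which this bound holds.

For $M$ large, all copies lie in a square $Q$ of $2n\times2n$ cells. Let $W$ be the set of cells formed by:
\begin{itemize}
\item the left column of $Q$, and every $\ell^7$-th row of $Q$ starting from the bottom;
\item a vertical segment from each end cell of each copy to the nearest such row;
\item one cell $z_0$ outside $Q$, immediately to the left of its left column.
\end{itemize}
Then $W$ is connected and, for $M$ large,
\[
|W|\le Cn+Cn^2\ell^{-7}+CMr\ell^{-10}\ell^7\le CMr\ell^{-3}.
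\]
Call a cell a \emph{hub} if it lies in $W$ or is used by several copies. Call the other used cells \emph{private}. There are at most $CMr\ell^{-3}$ hubs, and the same bound holds for the number of pairs (copy, hub used by that copy).

\smallskip\noindent
\emph{Step 2: The wiring diagram.} Form a multigraph whose vertices are the hubs and the passages through private cells. Each link of each copy gives an edge, with each of its two ends attached to the corresponding hub or passage. Passages have degree two. A hub can have odd degree only if it is an end cell, and then it lies in $W$.

Pair up the vertices of odd degree and join each pair by a path of new edges along $W$. All degrees are now even. Next, for every two adjacent hubs, replace the edges between them by one edge if their number is odd, and by two edges if their number is even, zero included. The resulting multigraph $G$ still has even degrees. It is connected, because $W$ is connected, every strand ends in $W$, and every hub outside $W$ lies on a strand. The hub $z_0$ has degree two.

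Each edge of $G$ joins two adjacent cells. We give it a position in $\{1,\dots,\ell\}$ along their common side. If one of the cells is private, this is the position of the original link. Between two hubs we use positions $1$ and $2$. Different edges across the same side get different positions, since a private cell is used by only one copy.

Number the edges at each hub in their cyclic order around the cell. Applying Lemma~\ref{lemma-split} to the hubs one at a time turns $G$ into a single cycle. This cycle contains every passage through a private cell. Everything so far is deterministic.

\smallskip\noindent
\emph{Step 3: Realization in the lattice.} Now partition $\Z^2$ into larger squares of side $\ell+4$, one for each cell. Each is a translate of $\{-1,\dots,\ell+2\}^2$, and consists of a \emph{core} $\{1,\dots,\ell\}^2$ surrounded by an inner ring and an outer ring. Let $\Lambda$ be the smallest rectangle containing the squares of $Q$ and of $z_0$.

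Draw each edge of $G$ as the lattice edge between the two outer rings at its position. Its endpoint in a square is the start of a straight \emph{spoke} of two edges, which leads through the inner ring to a peripheral vertex of the core. Different spokes of a square meet each ring in different vertices, and in the same cyclic order. We complete the drawing as follows:
\begin{itemize}
\item In a private cell, we draw the entire spokes. They end at the entrances and exits of the passages.
\item In a hub other than $z_0$, we treat each interval of the shallow pairing separately. Its first and last edges are continued along their spokes to the inner ring and joined along that ring. The consecutive pairs between them are joined along the outer ring. All these paths are vertex-disjoint.
\item In $z_0$, the two edges arrive on the right side. We continue the one at position $1$ straight across to a vertex $b$ on the left side of $\Lambda$. We let the other stop at its endpoint, which we call $a$.
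\end{itemize}

We may generate the configuration in the cores of the private cells from $M$ independent percolation configurations, one for each copy. Each core is copied from the corresponding cell of the copy that uses it. With probability at least $\e^{-(\kappa+C\epsilon)Mr}$, all $M$ configurations satisfy (1--3) of Proposition~\ref{prop-blueprint}. Given this, call the beads of the passages through private cells \emph{active}.

We now require that all drawn edges be open. We also require that every other edge outside the private cores be closed if it meets a drawn path or an active bead. These edges are independent of the private cores. By Proposition~\ref{prop-blueprint}(2) and the bounds on the numbers of links and hubs, their number is at most
\[
CMr\ell^{-1/2}+C\ell^2\cdot Mr\ell^{-3}\le C\epsilon Mr.
\]
So the whole event still has probability at least $\e^{-(\kappa+C\epsilon)Mr}$, with a larger $C$.

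On this event the cluster of $a$ consists of the active beads and the drawn paths, arranged in series from $a$ to $b$. The beads of one copy in one cell are disjoint, so their resistances add up to at most $\ell^2$. Hence at most $CMr\ell^{-1}$ of the total resistance has been lost in the hubs. By Proposition~\ref{prop-blueprint}(3),
\[
(1-C\epsilon)Mr\le R_\Lambda(a,b)<\infty.
\]
Given a large $s$, let $M$ be the least integer with $(1-C\epsilon)Mr\ge s$. The sides of $\Lambda$ are at most $(2n+1)(\ell+4)\le C_\epsilon\sqrt s$. Since $\epsilon$ was arbitrary and $C$ does not depend on it, the theorem follows.
\end{proof}

\end{document}
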